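\documentclass[11pt]{amsart}

\usepackage[a4paper,margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\dimH}{\dim_{\mathcal H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Vol}{\mathcal V}
\newcommand{\one}{\mathbf 1}

\title{Areas of Triangles Below the Falconer Exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

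\begin{document}

\begin{abstract}
We show that in high dimensions the areas of triangles fill an interval below the exponent $d/2$ of the Falconer distance problem. There are absolute constants $c>0$ and $d_0$ with the following property. If $d\geq d_0$ and $E\subset\R^d$ is compact with $\dimH(E)>(\frac12-c)d$, then the areas of the triangles with one vertex at $x$ and two vertices in $E$ form a set with nonempty interior, for every $x$ outside a set of dimension at most $(\frac12-c)d$. The previous thresholds were $d/2$ for positive measure and $(d+1)/2$ for nonempty interior. We obtain similar results for angles, perimeters, and volumes of $k$-simplices with $k-2$ prescribed vertices.

The main step is a structure theorem for the Fourier transform of the joint distribution of the three side lengths. It rests on a matrix-valued uncertainty principle and an inverse theorem for entropy whose constants do not depend on $d$. In the other direction, we show that the threshold for triangle areas is at least $d/3-O(1)$, and that it rises to $d/2-O(1)$ if one vertex is prescribed or if the whole base is pinned.
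\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

\subsection{Distances and the exponent \texorpdfstring{$d/2$}{d/2}}

Let $E\subset\R^d$, $d\geq2$, be compact. Falconer \cite{Falconer} showed that the distance set
\begin{equation*}
\Delta(E)=\{|x-y|:x,y\in E\}
\end{equation*}
has positive Lebesgue measure when $\dimH(E)>(d+1)/2$, and that no threshold below $d/2$ is possible. Mattila and Sj\"olin \cite{MattilaSjolin} obtained nonempty interior under the same hypothesis. A proof that $d/2$ suffices for positive measure was recently released by OpenAI \cite{OpenAI}; see also \cite{InamiEtAl}.

The exponent $d/2$ is also a natural barrier for other configuration problems. At that dimension, the Plancherel bound for the kernel $e^{i\xi x\cdot y}$ on a Frostman measure stops giving decay. There is an algebraic obstruction as well. The set $\mathbb F_p^d$ is half-dimensional in $\mathbb F_{p^2}^d$, and every integer polynomial in the coordinates of its points takes at most $p$ values. An argument that goes below $d/2$ must therefore distinguish $\R$ from a field with a large subfield.

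We cross this barrier, by a fixed proportion of $d$, for configurations of three points. The main case is the area of a triangle, treated in Theorem~\ref{thm:area}.

\subsection{Three-point configuration maps}

For $x,y,z\in\R^d$, write
\begin{equation*}
g=(y\cdot z,\ z\cdot x,\ x\cdot y),\qquad p=(|x|^2,|y|^2,|z|^2).
\end{equation*}
We call a smooth real function $F(g,p)$ on an open set $U\subset\R^3\times\R^3$ \textit{nondegenerate} if
\begin{equation*}
\partial_{g_1}F\,\partial_{g_2}F\,\partial_{g_3}F\neq0
\qquad\text{and}\qquad
\det\nabla_g^2F\neq0
\end{equation*}
throughout $U$. An \textit{$s$-Frostman measure} is a compactly supported probability measure with $\mu(B(x,r))\leq C_\mu r^s$ for all $x$ and $r$. Given such a measure and $\chi\in C_c^\infty(U)$, define the pinned configuration measure $\nu_x$ on $\R$ by
\begin{equation*}
\int\varphi\,d\nu_x=\iint\varphi(F(g,p))\,\chi(g,p)\,d\mu(y)\,d\mu(z).
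\end{equation*}

\begin{theorem}[Continuous pinned densities below $d/2$]\label{thm:general}
There are absolute constants $c>0$ and $d_0$ with the following property. Let $d\geq d_0$, let $\lambda$ and $\mu$ be $(\frac12-c)d$-Frostman measures on $\R^d$, let $F$ be nondegenerate on $U$, and let $\chi\in C_c^\infty(U)$. Then $\nu_x$ has a continuous density for $\lambda$-almost every $x$.
\end{theorem}

The letters $c$ and $d_0$ denote these constants in all the statements below. We have not optimized them: the proof gives a very small $c$, and $d_0=\lceil10/c\rceil$.

\begin{corollary}[Angles and perimeters]\label{cor:angles}
Let $d\geq d_0$, and let $E\subset\R^d$ be compact with $\dimH(E)>(\frac12-c)d$. Then each of the sets
\begin{equation*}
\{\angle yxz:y,z\in E\setminus\{x\}\},\qquad
\{|x-y|+|y-z|+|z-x|:y,z\in E\}
\end{equation*}
has nonempty interior for some $x\in E$.
\end{corollary}

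For comparison, Iosevich and Palsson \cite{IosevichPalsson} proved that the set of angles has positive measure when $\dimH(E)>d/2$.

The idea of the proof is as follows. Call an integer $\xi$ of size about $R$ resonant for two pieces of $\mu$ if the kernel $e^{i\xi x\cdot y}$ does not have very strong cancellation between them. For pieces of two orthogonal subspaces, every $\xi$ is resonant. However, three subspaces of dimension close to $d/2$ cannot be mutually orthogonal. We prove a robust form of this observation for arbitrary Frostman measures. After a suitable partition of $\mu$, if each pair among three pieces has a resonant frequency, then each pair has at most $R^{1/8}$ of them. The distribution of $g$ therefore has a sparse Fourier transform, and the curvature of $F$ does the rest.

\subsection{Volumes of simplices}

We use the notation of Palsson and Psaromiligkos \cite{PP}. Put
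\begin{equation*}
\operatorname{Vol}_k(x_0,\ldots,x_k)=|(x_1-x_0)\wedge\cdots\wedge(x_k-x_0)|.
\end{equation*}
Let $\Vol_k(E)$ be the set of its values with all vertices in $E$. Let $\Vol_k^{x_0,\ldots,x_j}(E)$ be the set of its values when $x_0,\ldots,x_j$ are fixed and the other vertices range over $E$.

Shmerkin and Yavicoli \cite{ShmerkinYavicoli} found the sharp threshold $d-1$ for positive measure when $k=d$. For $k<d$, Gaitan Montejo and Palsson \cite{GaitanPalsson} obtained $\max\{k-1,d-k+1\}$. Borges, Foster, Iosevich, Ou and Palsson \cite{BFIOP} lowered this to $\max\{k-1,(d-k+2)/2\}$, with the whole base pinned. For triangles their threshold is $d/2$.

For nonempty interior, Palsson and Psaromiligkos \cite{PP}, building on work of Greenleaf, Iosevich and Taylor \cite{GIT}, proved that $\Vol_2^{x}(E)$ contains an interval for every $x\in\R^d$ when $\dimH(E)>(d+1)/2$. They deduced the threshold $(d+k-1)/2$ for $k\geq3$, with two prescribed vertices. Our main result is the following.

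\begin{theorem}[Pinned triangle areas]\label{thm:area}
Let $d\geq d_0$, and let $E\subset\R^d$ be compact with
\begin{equation*}
\dimH(E)>\Big(\frac12-c\Big)d.
\end{equation*}
Then
\begin{equation*}
\dimH\{x\in\R^d:\Vol_2^x(E)\text{ has empty interior}\}\leq\Big(\frac12-c\Big)d.
\end{equation*}
In particular, $\Vol_2^x(E)$ has nonempty interior for some $x\in E$, and so does $\Vol_2(E)$.
\end{theorem}

To our knowledge, no threshold below $d/2$ was known for triangle areas in any dimension, even for positive measure and without pins. Some restriction on $d$ is needed, since a line in the plane has dimension $d/2$ and determines a single area.

The projection argument of \cite{PP} carries the gain over to larger simplices.

\begin{theorem}[Simplex volumes with $k-2$ prescribed vertices]\label{thm:simplices}
Let $k\geq3$ and $d-k+3\geq d_0$. Let $x_0,\ldots,x_{k-3}\in\R^d$ be affinely independent, and let $E\subset\R^d$ be compact with
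\begin{equation*}
\dimH(E)>\frac{d+k-3}{2}-c\,(d-k+3).
\end{equation*}
Then $\Vol_k^{x_0,\ldots,x_{k-3},x}(E)$ has nonempty interior for some $x\in E$.
\end{theorem}

For fixed $k$, this lowers the threshold of \cite{PP} by about $cd$. For $k\geq5$ it also prescribes more vertices, as was proposed in \cite[Section~8]{PP}.

Our last result limits both the size of $c$ and the amount of pinning.

\begin{theorem}[Lower bounds]\label{thm:examples}
Let $k\geq2$ and $s>0$. In each of the following cases there is a compact set $E\subset\R^d$ with $\dimH(E)\geq s$ and the stated property.
\begin{enumerate}
\item If $s<\lfloor d/(k+1)\rfloor-k-1$: the set $\Vol_k(E)$ has measure zero.
\item If $s<\lfloor d/2\rfloor-k-1$: the set $\Vol_k^{x_0,\ldots,x_{k-1}}(E)$ has measure zero for all $x_0,\ldots,x_{k-1}\in E$.
\item If $s<\lfloor d/2\rfloor-2$: the set $\Vol_2^0(E)$ has measure zero.
\end{enumerate}
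\end{theorem}

For large $d$, part (1) improves the lattice bound $d/(2k)$ of \cite{BFIOP}. Parts (2) and (3) show that the base-pinned theorem of \cite{BFIOP} and the triangle theorem of \cite{PP} are sharp up to additive constants independent of $d$. Thus Theorem~\ref{thm:area} cannot hold with a second pin, and its exceptional set can be nonempty.

\subsection{Organization}

Section~\ref{sec:preliminaries} attaches a matrix-valued profile to a random vector and proves three lemmas about it. Section~\ref{sec:sparse} uses them to bound the number of resonant frequencies. Section~\ref{sec:pinned} proves Theorem~\ref{thm:general}, and Section~\ref{sec:consequences} derives the results on triangles and simplices. Section~\ref{sec:examples} proves Theorem~\ref{thm:examples}. Section~\ref{sec:future} lists open problems.

\section{Preliminaries on Gaussian profiles}\label{sec:preliminaries}

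Throughout the paper, the constants implied by $O(\cdot)$ are absolute. In particular they do not depend on $d$ or $c$. The Fourier transform is the unitary operator $\mathcal Ff(\zeta)=\widehat f(\zeta)=(2\pi)^{-d/2}\int f(x)e^{-ix\cdot\zeta}\,dx$. Inequalities between symmetric matrices are in the sense of quadratic forms.

\subsection{The error matrix}

Let $X$ be a random vector in $\R^d$ with finite second moment, and let $Z$ be an independent standard Gaussian vector. With $h$ denoting differential entropy, define for $u\in\R$
\begin{equation*}
H_X(u)=h(e^uX+Z)-h(Z),\qquad
Q_X(u)=\E\operatorname{Cov}(Z\mid e^uX+Z).
\end{equation*}
Thus $H_X(u)\geq0$ is the mutual information between $X$ and $e^uX+Z$, and $Q_X(u)$ is the mean square error matrix of the best estimate of $Z$. If $X$ looks like a subspace at scale $e^{-u}$, then $Q_X(u)$ is close to the orthogonal projection onto that subspace.

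For $r\neq0$ and for $X'$ independent of $(X,Z)$, we have
\begin{equation}\label{eq:basic}
0\leq Q_X\leq\Id,\qquad Q_{rX}(u)=Q_X(u+\log|r|),\qquad Q_{X+X'}\geq Q_X.
\end{equation}
The last inequality holds because revealing $X'$ can only reduce the error. We use de Bruijn's identity in the form proved by Guo, Shamai and Verd\'u \cite{GSV}:
\begin{equation}\label{eq:debruijn}
H_X'(u)=\tr Q_X(u).
\end{equation}
Finally, the density $f$ of $X+Z$ satisfies $\nabla\log f(y)=-\E[Z\mid X+Z=y]$. Hence
\begin{equation}\label{eq:fisher}
\int\frac{\nabla f\,\nabla f^T}{f}=\Id-Q_X(0).
\end{equation}

\subsection{An uncertainty principle at each scale}

The next lemma is a matrix form of Carlen's identity for the coherent state transform \cite{Carlen}.

\begin{lemma}[Matrix uncertainty principle]\label{lem:uncertainty}
Let $\psi$ be a Schwartz function with $\|\psi\|_2=1$. If $X$ has density $|\psi|^2$ and $Y$ has density $|\widehat\psi|^2$, then for every $u\in\R$,
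\begin{equation*}
Q_X(u)+Q_{2Y}(-u)\geq\Id.
\end{equation*}
\end{lemma}

\begin{proof}
After dilating $\psi$, we may assume $u=0$. Fix a unit vector $\omega$, let $\gamma(x)=(2\pi)^{-d/4}e^{-|x|^2/4}$, and let $\gamma_1(x)=(x\cdot\omega)\gamma(x)$. Put
\begin{equation*}
\Theta(q,\zeta)=\mathcal F[\psi\,\gamma(\cdot-q)](\zeta),\qquad
\Theta_1(q,\zeta)=\mathcal F[\psi\,\gamma_1(\cdot-q)](\zeta),\qquad P=|\Theta|^2.
\end{equation*}
By Plancherel's theorem, $\iint|\Theta_1|^2=1$, and $P$ is a probability density whose marginals are the laws of $X+Z$ and $Y+Z/2$.

Let $\partial_q$ and $\partial_\zeta$ be derivatives in the direction $\omega$. Then $\partial_q\Theta=\Theta_1/2$ and $\partial_\zeta\Theta=-i\Theta_1-i(q\cdot\omega)\Theta$. Therefore $\partial_qP=\operatorname{Re}(\overline\Theta\Theta_1)$ and $\partial_\zeta P=2\operatorname{Im}(\overline\Theta\Theta_1)$, and so
\begin{equation*}
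\iint_{P>0}\frac{(\partial_qP)^2}{P}+\frac14\iint_{P>0}\frac{(\partial_\zeta P)^2}{P}\leq\iint|\Theta_1|^2=1.
\end{equation*}
By Cauchy--Schwarz, each integral on the left is at least the corresponding integral for the marginal. By \eqref{eq:fisher}, this gives
\begin{equation*}
\omega^T(\Id-Q_X(0))\,\omega+\omega^T(\Id-Q_{2Y}(0))\,\omega\leq1.\qedhere
\end{equation*}
\end{proof}

\subsection{An inverse theorem}

Hochman's inverse theorem \cite{Hochman} says that a measure whose entropy hardly grows under self-convolution looks like a subspace at most scales. We need a statement of this kind that is uniform in $d$.

\begin{lemma}[Dimension-free inverse theorem]\label{lem:inverse}
Let $X'$ be an independent copy of $X$, and let $b(u)=\tr(Q_{X+X'}(u)-Q_X(u))$. For all $u\in\R$ and $L>0$,
\begin{equation*}
\tr\big[(\Id-Q_X(u))\,Q_X(u+L)\big]\leq e^{-L}d+2e^L\sqrt{d\,b(u)}.
\end{equation*}
\end{lemma}

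\begin{proof}
We may assume $u=0$. Write $b=b(0)$, $J=\Id-Q_X(0)$, $\eps=e^{-L}$, and $\|W\|=(\E|W|^2)^{1/2}$. Let $\Phi(y)=\E[Z\mid X+Z=y]$. Since $\Phi(X+Z)=\E[Z\mid X+Z,X']$, Pythagoras' theorem gives
\begin{equation*}
\big\|\Phi(X+Z)-\E[Z\mid X+X'+Z]\big\|^2=b.
\end{equation*}
The same holds with $X$ and $X'$ interchanged, so $\|\Phi(X+Z)-\Phi(X'+Z)\|\leq2\sqrt b$. Let $\overline\Phi(z)=\E\,\Phi(X'+z)$. Averaging over $X'$ gives
\begin{equation}\label{eq:noise}
\|\Phi(X+Z)-\overline\Phi(Z)\|\leq2\sqrt b.
\end{equation}

We have $\E\,\overline\Phi(Z)=0$, $\|\overline\Phi(Z)\|\leq\sqrt d$, and
\begin{equation*}
\E[\overline\Phi(Z)Z^T]=\E[\Phi(X+Z)Z^T]=\E[\Phi(X+Z)\Phi(X+Z)^T]=J.
\end{equation*}
Hence the Hermite expansion of $\overline\Phi(z)$ is $Jz$ plus terms of degree at least two. Write $Z=\eps Z_1+\sqrt{1-\eps^2}\,Z_2$, with $Z_1,Z_2$ independent standard Gaussians. Conditioning on $Z_1$ multiplies the terms of degree $j$ by $\eps^j$. Thus
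\begin{equation*}
\big\|\E[\overline\Phi(Z)\mid Z_1]-\eps JZ_1\big\|\leq\eps^2\sqrt d.
\end{equation*}
Let $\Psi=\E[\Phi(X+Z)\mid X,Z_1]$. Conditioning \eqref{eq:noise} on $(X,Z_1)$, we obtain
\begin{equation*}
\|JZ_1-\eps^{-1}\Psi\|\leq\eps\sqrt d+2\eps^{-1}\sqrt b.
\end{equation*}
Now $\Psi$ is a function of $e^LX+Z_1$. The best estimate of $JZ_1$ by such a function has mean square error $\tr(JQ_X(L)J)$. The lemma follows from the Cauchy--Schwarz inequality $\tr(JQ_X(L))^2\leq d\,\tr(JQ_X(L)J)$.
\end{proof}

\subsection{Approximate reflection symmetries}

A function of nearly unit length cannot be nearly odd about too many centers.

\begin{lemma}[Few reflections]\label{lem:reflections}
There is an absolute constant $\eps_0>0$ with the following property. Let $G$ be a measurable map from $[0,1]$ to the closed unit ball of a Euclidean space, with $\int_0^1(1-|G|^2)\leq\eps_0$. Then
\begin{equation*}
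W=\Big\{w\in[0,1]:\int_0^w|G(u)+G(w-u)|^2\,du\leq\eps_0\Big\}
\end{equation*}
has measure less than $1/10$.
\end{lemma}

\begin{proof}
Let $\eps_0=\eta^2$, where $1/\eta$ is a large multiple of $200$, and suppose that $|W|\geq1/10$. Some interval $I\subset[1/20,1]$ of length $\eta$ has $|W\cap I|\geq\eta/20$. Fix $w_0\in W\cap I$, and set $D=w_0-(W\cap I)\subset[-\eta,\eta]$.

Let $0\leq\theta\leq1$ be a $200$-Lipschitz function that equals $1$ within distance $1/200$ of $w_0/2$ and vanishes beyond distance $1/100$. Put $f=\theta G$. If $t=w_0-w\in D$ and $u\in\supp\theta$, then $u\in[0,w]$, $u+t\in[0,w_0]$, and
\begin{equation*}
G(u+t)-G(u)=[G(u+t)+G(w_0-u-t)]-[G(u)+G(w-u)].
\end{equation*}
Hence
\begin{equation}\label{eq:translate}
\|f(\cdot+t)-f\|_{L^2(\R)}^2=O(\eta^2)
\end{equation}
for all $t\in D$.

For $\zeta\neq0$ and $0<\kappa<1$, the set of $t\in[-\eta,\eta]$ with $|e^{i\zeta t}-1|\leq\kappa\min\{1,|\zeta|\eta\}$ has measure $O(\kappa\eta)$. For a small absolute $\kappa$, it contains at most half of $D$. Therefore
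\begin{equation*}
\sup_{|t|\leq\eta}|e^{i\zeta t}-1|^2\leq\frac{8}{\kappa^2|D|}\int_D|e^{i\zeta t}-1|^2\,dt.
\end{equation*}
By Plancherel's theorem, \eqref{eq:translate} then holds for all $|t|\leq\eta$. Let $I_0$ be the interval of length $\eta$ centered at $w_0/2$. It follows that
\begin{equation*}
2\eta\int_{I_0}|G|^2-2\Big|\int_{I_0}G\Big|^2=\iint_{I_0\times I_0}|G(u)-G(u')|^2\,du\,du'=O(\eta^3).
\end{equation*}
On the other hand, $\int_{I_0}|G|^2\geq\eta-\eta^2$. Also $|\int_{I_0}G|\leq\eta^{3/2}/2$, because $w_0\in W$ and $I_0=w_0-I_0$. So the left side is at least $2\eta^2-3\eta^3$, a contradiction for small $\eta$.
\end{proof}

\section{Sparsity of resonant frequencies}\label{sec:sparse}

In this section $c$ is a small absolute constant, chosen at the end, and $d\geq10/c$. Let $\mu$ be a $(\frac12-c)d$-Frostman measure supported in the closed unit ball. For Borel sets $A,B$, define
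\begin{equation*}
\beta_\xi(A,B)=\sup_{|f_1|,|f_2|\leq1}\Big|\int_A\int_Be^{i\xi x\cdot y}f_1(x)f_2(y)\,d\mu(y)\,d\mu(x)\Big|.
\end{equation*}
This quantity is symmetric, and it is monotone and subadditive in each set. Fix $C_0\geq1$, and let
\begin{equation*}
\Xi=\{\xi\in\Z:R/C_0\leq|\xi|\leq C_0R\}.
\end{equation*}
The set of \textit{resonant frequencies} of the pair $A,B$ is
\begin{equation*}
\Sigma(A,B)=\{\xi\in\Xi:\beta_\xi(A,B)>R^{-7}\mu(A)\mu(B)\}.
\end{equation*}

\begin{proposition}[Sparse resonance principle]\label{prop:sparse}
For all sufficiently large $R$, there is a Borel partition $\R^d=A_0\cup A_1\cup\cdots\cup A_M$ with the following properties.
\begin{enumerate}
\item $\beta_\xi(A_0,\R^d)\leq R^{-7}$ for every $\xi\in\Xi$.
\item Let $A,B,C\in\{A_1,\ldots,A_M\}$, not necessarily distinct. If $\Sigma(A,B)$, $\Sigma(B,C)$ and $\Sigma(C,A)$ are all nonempty, then each has at most $R^{1/8}$ elements.
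\end{enumerate}
\end{proposition}

We use the notation
\begin{equation*}
n=\log R,\qquad K=R^{cd}\geq R^{10},\qquad V=R^{-d/2}.
\end{equation*}
Constants implied by $\lesssim$ may depend on $c$, $d$, $C_\mu$ and $C_0$, and $R$ is large in terms of these. We write $X\lessapprox Y$ for $X\leq K^{O(1)}Y$, so that $\lessapprox$ absorbs $\lesssim$. A \textit{grid cube} is a cube $R^{-1}(a+[0,1)^d)$ with $a\in\Z^d$.

\subsection{Decomposition into sets of small doubling}

Put
\begin{equation*}
N(A,S)=\|\one_S\mathcal F\one_A\|_{L^2\to L^2}\leq1.
\end{equation*}
By conjugation and scaling, $N(A,-S)=N(A,S)$ and $N(A,\xi B)=N(B,\xi A)$. The operator norms of $T^*T$ and $TT^*$ are at most their Hilbert--Schmidt norms, so
\begin{equation}\label{eq:HS}
N(A,S)^4\lesssim\iint_{A\times A}|\widehat{\one_S}(x-x')|^2\,dx\,dx',
\qquad
N(A,S)^4\lesssim\iint_{S\times S}|\widehat{\one_A}(\zeta-\zeta')|^2\,d\zeta\,d\zeta'.
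\end{equation}

Call a union $A\subset B(0,2)$ of grid cubes \textit{regular} if
\begin{equation}\label{eq:regular}
|A|\gtrapprox V,\qquad
|A\pm A\pm A\pm A|\lessapprox V,\qquad
|A\cap B(x,r)|\lessapprox r^{d/2}V
\end{equation}
for all choices of signs, all $x$, and $1/R\leq r\leq1$. The absolute exponents implicit here are those produced by the next lemma.

We use the Balog--Szemer\'edi--Gowers theorem and the Pl\"unnecke--Ruzsa inequalities in the following combined form \cite[Sections~2.5, 6.4 and 6.5]{TaoVu}. If $L\geq2$ and a finite set $\mathsf A\subset\Z^d$ contains at least $(\#\mathsf A)^3/L$ solutions of $a_1+a_2=a_3+a_4$, then some $\mathsf A'\subset\mathsf A$ satisfies
\begin{equation}\label{eq:BSG}
\#\mathsf A'\geq L^{-O(1)}\#\mathsf A,\qquad
\#(\mathsf A'\pm\mathsf A'\pm\mathsf A'\pm\mathsf A')\leq L^{O(1)}\#\mathsf A.
\end{equation}
The link between $N(A,S)$ and additive energy is the one used by Dyatlov and Zahl \cite{DyatlovZahl} for the fractal uncertainty principle.

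\begin{lemma}[Decomposition]\label{lem:decomposition}
There is a partition satisfying Proposition~\ref{prop:sparse}(1) in which $A_1,\ldots,A_M$ are regular, and $N(A_i,\xi A_j)\gtrapprox1$ whenever $i,j\geq1$ and $\xi\in\Sigma(A_i,A_j)$.
\end{lemma}

\begin{proof}
Let $m$ be the density that is constant on each grid cube and gives it the same mass as $\mu$. Then $\|m\|_2^2\leq\|m\|_\infty\lesssim K/V$. We claim that, for unions $A,B$ of grid cubes and $\xi\in\Xi$,
\begin{equation}\label{eq:beta}
\beta_\xi(A,B)\lesssim V\,N(A,\xi B)\,\|m\one_A\|_2\|m\one_B\|_2\lesssim K\,N(A,\xi B).
\end{equation}
To see this, let $x,y$ be independent with law $\mu$. Choose $\tilde x,\tilde y$ independently and uniformly in the grid cubes containing them. Then $\xi x\cdot y=\xi\tilde x\cdot\tilde y+\mathbf u\cdot\mathbf v$, where
\begin{equation*}
\mathbf u=(\xi(x-\tilde x),\tilde x),\qquad \mathbf v=(y,\xi(y-\tilde y))
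\end{equation*}
have size $\lesssim1$. Expand $e^{i\mathbf u\cdot\mathbf v}=\sum_\alpha i^{|\alpha|}\mathbf u^\alpha\mathbf v^\alpha/\alpha!$ and condition on $(\tilde x,\tilde y)$. This bounds $\beta_\xi(A,B)$ by a constant times the same quantity for the measure $m\,dx$, and \eqref{eq:beta} follows by scaling.

Let $\Omega=\{m>K^{-3}/V\}$. Since $\|m\one_{\Omega^c}\|_2^2\leq K^{-3}/V$, estimate \eqref{eq:beta} gives $\beta_\xi(\Omega^c,\R^d)\lesssim K^{-1}$. Moreover $|\Omega|\leq K^3V$, and for $1/R\leq r\leq1$,
\begin{equation*}
|\Omega\cap B(x,r)|\lesssim K^3Vr^{(1/2-c)d}\leq K^4r^{d/2}V.
\end{equation*}

Suppose that $A\subset\Omega$ is a union of grid cubes with $N(A,\xi\Omega)>K^{-2}$ for some $\xi\in\Xi$. By \eqref{eq:HS} and Cauchy--Schwarz,
\begin{equation*}
K^{-8}\lesssim|\xi\Omega|^{3/2}\|\widehat{\one_A}\|_4^2.
\end{equation*}
Since $|\xi\Omega|\lessapprox1/V$, we get $\|\one_A*\one_A\|_2^2\gtrapprox V^3$. The set $\mathsf A\subset\Z^d$ that indexes the cubes of $A$ therefore has $\gtrapprox R^{3d/2}$ additive quadruples. It has $\lessapprox R^{d/2}$ elements, and also $\gtrapprox R^{d/2}$ elements, since there are at most $(\#\mathsf A)^3$ quadruples. By \eqref{eq:BSG}, $A$ contains a regular set.

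Starting from $\Omega$, remove regular sets $A_1,\ldots,A_M$ until the remainder $\Omega_0$ satisfies $N(\Omega_0,\xi\Omega)\leq K^{-2}$ for all $\xi\in\Xi$. Let $A_0=\Omega_0\cup\Omega^c$. Then
\begin{equation*}
\beta_\xi(A_0,\R^d)\leq\beta_\xi(\Omega_0,\Omega)+2\beta_\xi(\Omega^c,\R^d)\lesssim K^{-1}\leq R^{-10},
\end{equation*}
which proves Proposition~\ref{prop:sparse}(1). Finally, $\mu(A_i)\geq K^{-3}|A_i|/V\gtrapprox1$ for $i\geq1$, so the last assertion follows from \eqref{eq:beta}.
\end{proof}

The next lemma shows that any two sets of measure about $1/V$ that carry Fourier mass from the same regular set overlap after a translation.

\begin{lemma}[Overlap of spectra]\label{lem:overlap}
For sets $A,A',S,S'$ of finite positive measure, with $A$ and $A'$ finite unions of cubes,
\begin{equation*}
\sup_\zeta|S\cap(S'+\zeta)|\gtrsim\frac{N(A,S)^4\,N(A',S')^4}{|A|\,|A'|\,|A-A'|\,|S|\,|S'|}.
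\end{equation*}
\end{lemma}

\begin{proof}
Let $\Phi=|\widehat{\one_S}|^2$ and $\Phi'=|\widehat{\one_{S'}}|^2$. By \eqref{eq:HS}, we may translate $A$ and $A'$ so that
\begin{equation*}
\int_A\Phi\gtrsim\frac{N(A,S)^4}{|A|},\qquad \int_{A'}\Phi'\gtrsim\frac{N(A',S')^4}{|A'|}.
\end{equation*}
Both $\Phi$ and $\Phi'$ have nonnegative Fourier transforms. Hence
\begin{equation*}
\int_A\Phi\int_{A'}\Phi'\leq\int_{A-A'}\int\Phi(x)\Phi'(x-z)\,dx\,dz\leq|A-A'|\int\Phi\Phi'.
\end{equation*}
By Plancherel's theorem,
\begin{equation*}
\int\Phi\Phi'\lesssim\int|S\cap(S'+\zeta)|^2\,d\zeta\leq|S||S'|\sup_\zeta|S\cap(S'+\zeta)|.\qedhere
\end{equation*}
\end{proof}

\subsection{Profiles of regular sets}

Let $A$ be regular, and let $U_A$ be uniformly distributed on $A$. Write $H_A$ and $Q_A$ for $H_{U_A}$ and $Q_{U_A}$, and define
\begin{equation*}
G_A(u)=d^{-1/2}(2Q_A(u)-\Id).
\end{equation*}
We give matrices the Hilbert--Schmidt norm, so $|G_A(u)|\leq1$ for all $u\in\R$. In the integrals below, moving an endpoint by a distance $\lesssim1$ causes an error that is negligible for large $R$. We do this without comment.

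Call a random vector $X$ \textit{small} if $\E|X|^2\lessapprox1$ and $X$ lies, with probability at least $1-2/K$, in a union of $\lessapprox R^{d/2}$ grid cubes. In that case
\begin{equation}\label{eq:small}
H_X(n)\leq\tfrac12dn+O(cdn).
\end{equation}
Indeed, $H_X(n)$ exceeds the Shannon entropy of the grid cube containing $X$ by at most $d$. If the exceptional event has probability $\eps\leq2/K$, this entropy is at most
\begin{equation*}
\log2+\log(K^{O(1)}R^{d/2})+O\big(\eps d\log(2+R^2\,\E|X|^2/\eps)\big),
\end{equation*}
and the last term tends to zero as $R\to\infty$. Note that any union of translates of a grid cube with measure $\lessapprox V$ meets $\lessapprox R^{d/2}$ grid cubes.

The vector $U_A$ is small. By \eqref{eq:regular}, the density of $e^uU_A+Z$ is $\lessapprox e^{-du/2}$ for $0\leq u\leq n$. Thus, for such $u$,
\begin{equation}\label{eq:entropy}
H_A(0)\lesssim1,\qquad H_A(u)\geq\tfrac12du-O(cdn),\qquad H_A(n)\leq\tfrac12dn+O(cdn).
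\end{equation}

Suppose that $X$ is independent of $U_A$ and that $X+U_A$ is small. Put $\Delta=Q_{X+U_A}-Q_A$. By \eqref{eq:basic}, \eqref{eq:debruijn}, \eqref{eq:small} and \eqref{eq:entropy},
\begin{equation}\label{eq:absorb}
Q_X\leq Q_A+\Delta,\qquad \Delta\geq0,\qquad \int_0^n\tr\Delta=O(cdn).
\end{equation}
We combine this with an elementary fact. If $-\Id\leq T\leq\Id$ and $T\geq-\Delta$ with $\Delta\geq0$, then
\begin{equation}\label{eq:trace}
|T|^2\leq\tr T+2\tr\Delta,
\end{equation}
because $|T|^2$ is at most the trace norm of $T=(T+\Delta)-\Delta$.

\begin{lemma}[Profiles are slowly varying and nearly of unit length]\label{lem:unit}
If $A$ is regular and $|t|\leq2$, then
\begin{equation*}
\int_0^n(1-|G_A(u)|^2)\,du+\int_0^n|G_A(u+t)-G_A(u)|^2\,du=O(c^{1/4}n).
\end{equation*}
\end{lemma}

\begin{proof}
The sum of two independent copies of $U_A$ is small. So the function $b$ in Lemma~\ref{lem:inverse} satisfies $\int_0^nb=O(cdn)$. Let $L_0=\frac14\log(1/c)$ and $L_0\leq L\leq L_0+2$. That lemma and Cauchy--Schwarz give
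\begin{equation*}
\int_0^n\tr\big[(\Id-Q_A(u))Q_A(u+L)\big]\,du=O(c^{1/4}dn).
\end{equation*}
With $Q=Q_A(u)$ and $Q'=Q_A(u+L)$, we have
\begin{equation*}
1-\langle G_A(u),G_A(u+L)\rangle=\frac2d\Big(2\tr[(\Id-Q)Q']+\tr Q-\tr Q'\Big).
\end{equation*}
The integral of $\tr Q-\tr Q'$ is at most $Ld$, so the left side has integral $O(c^{1/4}n)$. For $G,G'$ in the unit ball, $2(1-\langle G,G'\rangle)$ dominates both $1-|G|^2$ and $|G-G'|^2$. To finish, write $t$ as the difference of two admissible values of $L$.
\end{proof}

\begin{lemma}[One resonance gives a reflection]\label{lem:dual}
Let $A,B$ be regular, let $\xi\in\Xi$, and suppose that $N(A,\xi B)\gtrapprox1$. Then, with $w=\log|2\xi|$,
\begin{equation*}
\int_0^n|G_A(u)+G_B(w-u)|^2\,du=O(cn).
\end{equation*}
\end{lemma}

\begin{proof}
Fix a smooth probability density $\phi$ supported in $(0,1)^d$, and put
\begin{equation*}
\psi=\one_A*\one_A*R^d\phi(R\,\cdot).
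\end{equation*}
This function vanishes outside a translate $A'$ of $A+A+A$. Hence $\|\psi\|_2^2\geq|A|^4/|A'|\gtrapprox V^3$. Let $X$ and $Y$ have densities proportional to $|\psi|^2$ and $|\widehat\psi|^2$, and be independent of $U_A$ and $U_B$. Then $X+U_A$ is small by \eqref{eq:regular}.

We claim that $Y/\xi+U_B$ is also small. First, $\E|Y|^2=\|\nabla\psi\|_2^2/\|\psi\|_2^2\lessapprox R^2$. Next, let $S_0=\{|\widehat{\one_A}|\geq\kappa V\}$. Since $|\widehat\psi|\lesssim|\widehat{\one_A}|^2$,
\begin{equation*}
\int_{S_0^c}|\widehat\psi|^2\lesssim\kappa^2V^2|A|,\qquad |S_0|\leq\frac{|A|}{\kappa^2V^2}.
\end{equation*}
For a suitable $\kappa=K^{-O(1)}$, we thus have $\Prob(Y\notin S_0)\leq1/K$ and $|S_0|\lessapprox1/V$.

If $S\subset S_0$ and $\Prob(Y\in S)\geq1/K$, then testing on $\psi$ gives $N(A',S)^2\geq1/K$. By Lemma~\ref{lem:overlap}, some translate of $\xi B$ meets $S$ in measure $\gtrapprox1/V$, uniformly in $S$. Starting from $S=S_0$, remove such translates one at a time. After $\lessapprox1$ steps, the remaining set has probability less than $1/K$. So with probability at least $1-2/K$, the vector $Y/\xi+U_B$ lies in a union of $\lessapprox1$ translates of $B+B$. This proves the claim.

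By \eqref{eq:absorb}, $Q_X\leq Q_A+\Delta_1$ and $Q_{Y/\xi}\leq Q_B+\Delta_2$, where $\Delta_j\geq0$ and $\int_0^n\tr\Delta_j=O(cdn)$. Since $Q_{2Y}(-u)=Q_{Y/\xi}(w-u)$, Lemma~\ref{lem:uncertainty} gives
\begin{equation*}
T(u):=Q_A(u)+Q_B(w-u)-\Id\geq-\Delta_1(u)-\Delta_2(w-u).
\end{equation*}
We have $|w-n|\lesssim1$. By \eqref{eq:debruijn} and \eqref{eq:entropy}, $\int_0^n\tr T\leq O(cdn)$. Hence $\int_0^n|T|^2=O(cdn)$ by \eqref{eq:trace}. This is the assertion, since $G_A(u)+G_B(w-u)=2d^{-1/2}T(u)$.
\end{proof}

Two resonances make $A$ almost invariant under a dilation. As in the proof of the discretized ring theorem \cite{Bourgain}, such dilations can then be added and subtracted.

\begin{lemma}[Two resonances give a translation]\label{lem:shift}
Let $A,B$ be regular, and let $\xi,\xi'\in\Xi$ satisfy $N(A,\xi B)\gtrapprox1$ and $N(A,\xi'B)\gtrapprox1$. If $|1-\xi'/\xi|=e^{-v}$ with $0\leq v\leq n$, then
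\begin{equation*}
\int_0^{n-v}|G_A(u+v)-G_A(u)|^2\,du=O(cn).
\end{equation*}
\end{lemma}

\begin{proof}
Put $r=\xi'/\xi$. Apply Lemma~\ref{lem:overlap} to the pairs $(B,\xi A)$ and $(B,\xi'A)$, and divide by $\xi$. This gives $z\in\R^d$ such that $D=A\cap(rA+z)$ has $|D|\gtrapprox V$. Ruzsa's triangle inequality yields
\begin{equation*}
|A+(1-r)A|\leq|A+A-rA|\leq\frac{|A+A-D|\,|D-rA|}{|D|}\leq\frac{|A+A-A|\,|r(A-A)|}{|D|}\lessapprox V.
\end{equation*}
So \eqref{eq:absorb} applies to an independent copy of $(1-r)U_A$. It gives
\begin{equation*}
T(u):=Q_A(u)-Q_A(u-v)\geq-\Delta(u).
\end{equation*}
By \eqref{eq:entropy},
\begin{equation*}
\int_v^n\tr T=H_A(n)-H_A(v)-H_A(n-v)+H_A(0)\leq O(cdn).
\end{equation*}
Now apply \eqref{eq:trace}.
\end{proof}

\subsection{Three mutually resonant sets}

\begin{proof}[Proof of Proposition~\ref{prop:sparse}]
Take the partition from Lemma~\ref{lem:decomposition}, and let $A,B,C$ be as in part (2). By symmetry it suffices to bound $\#\Sigma(A,B)$. Write $G=G_A$.

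Apply Lemma~\ref{lem:dual} to $(A,B)$, $(B,C)$ and $(C,A)$, obtaining parameters $w_1,w_2,w_3$. The composition of the three reflections $u\mapsto w_j-u$ is again a reflection. So with $w_0=w_1-w_2+w_3$, we have $|w_0-n|\lesssim1$ and
\begin{equation}\label{eq:odd}
\int_0^n|G(u)+G(w_0-u)|^2\,du=O(cn).
\end{equation}

Suppose that $\#\Sigma(A,B)>R^{1/8}$. Choose a subset $\Sigma$ with $\#\Sigma\gtrsim R^{1/8}$ whose elements have the same sign and have absolute values in an interval $[R_1,2R_1]$, where $|\log R_1-n|\lesssim1$. Let $\mathcal J$ be the set of integers $j$ such that $2^j\leq|\xi-\xi'|<2^{j+1}$ for some $\xi,\xi'\in\Sigma$. Then
\begin{equation}\label{eq:levels}
\#\Sigma\leq2^{\#\mathcal J}.
\end{equation}
Indeed, if $j=\max\mathcal J$, then $\Sigma$ is a union of two sets of diameter less than $2^j$, and \eqref{eq:levels} follows by induction.

Fix $j\in\mathcal J$ and a corresponding pair $\xi,\xi'$. Let $v=\log|\xi|-\log|\xi-\xi'|\geq0$, and let
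\begin{equation*}
I_j=w_0-\log R_1+[\,j\log2,\,(j+1)\log2\,).
\end{equation*}
Every point of $I_j$ is within distance $2$ of $w_0-v$. Apart from $\lesssim1$ values of $j$, which we discard, we have $v\leq n$ and $I_j\subset[0,n]$. Lemma~\ref{lem:shift} and \eqref{eq:odd} give
\begin{equation*}
\int_0^{n-v}|G(u)+G(w_0-v-u)|^2\,du=O(cn).
\end{equation*}
By Lemma~\ref{lem:unit}, every $w\in I_j$ therefore satisfies
\begin{equation*}
\int_0^w|G(u)+G(w-u)|^2\,du=O(c^{1/4}n).
\end{equation*}

The intervals $I_j$ are disjoint. By \eqref{eq:levels}, their total length is at least $n/10$ for large $R$. Also $\int_0^n(1-|G|^2)=O(c^{1/4}n)$ by Lemma~\ref{lem:unit}. The constants in these two bounds are absolute, so we can choose an absolute $c>0$ for which both are at most $\eps_0n$. The function $u\mapsto G(nu)$ then contradicts Lemma~\ref{lem:reflections}.
\end{proof}

\section{Pinned configuration measures and nonempty interior}\label{sec:pinned}

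\begin{proof}[Proof of Theorem~\ref{thm:general}]
Take $c$ from Section~\ref{sec:sparse}, and let $d_0=\lceil10/c\rceil$. After a dilation, we may assume that $\lambda$ and $\mu$ are supported in the unit ball. We may then assume that $\supp\chi\subset(-2,2)^6$. Let $\sigma=(\lambda+\mu)/2$. We shall prove that, for $|f_1|,|f_2|,|f_3|\leq1$ and large $R=|\tau|$,
\begin{equation}\label{eq:decay}
\Big|\iiint e^{i\tau F(g,p)}\chi(g,p)f_1(x)f_2(y)f_3(z)\,d\sigma(x)\,d\sigma(y)\,d\sigma(z)\Big|\lesssim R^{-9/8}.
\end{equation}
Here the constants may also depend on $F$ and $\chi$. Since $\lambda,\mu\leq2\sigma$, estimate \eqref{eq:decay} implies $\int|\widehat{\nu_x}(\tau)|\,d\lambda(x)\lesssim(1+|\tau|)^{-9/8}$. Hence $\widehat{\nu_x}\in L^1(\R)$ for $\lambda$-almost every $x$, which proves the theorem.

Choose $C_0$ so that $2/C_0\leq|\partial_{g_j}F|\leq C_0/2$ on $\supp\chi$ for $j=1,2,3$. On $(-\pi,\pi)^3$, expand
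\begin{equation*}
e^{i\tau F(g,p)}\chi(g,p)=\sum_{\xi\in\Z^3}\alpha_\xi(p)\,e^{i\xi\cdot g}.
\end{equation*}
If $\xi\notin\Xi^3$, then $|\tau\nabla_gF-\xi|\gtrsim R+|\xi|$ on $\supp\chi$. By integration by parts, these terms contribute $\lesssim R^{-2}$ in total. Since $\det\nabla_g^2F\neq0$, stationary phase \cite[Chapter~VIII]{Stein} gives
\begin{equation}\label{eq:stationary}
|\alpha_\xi(p)|\lesssim R^{-3/2}
\end{equation}
uniformly in $\xi$ and $p$.

For Borel sets $A,B,C$, put
\begin{equation*}
\Lambda_\xi(A,B,C)=\int_{A\times B\times C}\alpha_\xi(p)\,e^{i\xi\cdot g}f_1(x)f_2(y)f_3(z)\,d\sigma^{\otimes3}.
\end{equation*}
The Fourier coefficients of $\alpha_\xi$ in the three variables $p$ have $\ell^1$ norm $\lesssim\|\alpha_\xi\|_{C^2}\lesssim R^2$. Each exponential in $p$ is a product of functions of $x$, $y$ and $z$ separately. Freezing $z$, we obtain
\begin{equation}\label{eq:freeze}
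|\Lambda_\xi(A,B,C)|\lesssim R^2\beta_{\xi_3}(A,B)\,\sigma(C),
\end{equation}
where $\beta$ is defined using $\sigma$. The same holds for the other two pairs.

Apply Proposition~\ref{prop:sparse} to $\sigma$. The region where some variable lies in $A_0$ is a disjoint union of three product sets. By \eqref{eq:freeze}, its total contribution over $\xi\in\Xi^3$ is $\lesssim R^3R^2R^{-7}=R^{-2}$.

Now let $A,B,C\in\{A_1,\ldots,A_M\}$. The set
\begin{equation*}
\Sigma(B,C)\times\Sigma(C,A)\times\Sigma(A,B)
\end{equation*}
has at most $R^{3/8}$ elements, since either it is empty or Proposition~\ref{prop:sparse}(2) applies. Use \eqref{eq:stationary} for $\xi$ in this set and \eqref{eq:freeze} for the other $\xi\in\Xi^3$. This gives
\begin{equation*}
\sum_{\xi\in\Xi^3}|\Lambda_\xi(A,B,C)|\lesssim(R^{3/8}R^{-3/2}+R^{-2})\,\sigma(A)\sigma(B)\sigma(C).
\end{equation*}
Summing over $A,B,C$ proves \eqref{eq:decay}.
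\end{proof}

\begin{corollary}[One nondegenerate triple suffices]\label{cor:triple}
Let $d$, $\lambda$ and $\mu$ be as in Theorem~\ref{thm:general}. Suppose that $F$ is nondegenerate near the point $(g,p)$ determined by some $x^*\in\supp\lambda$ and $y^*,z^*\in\supp\mu$. Then there is $x\in\supp\lambda$ for which the set of values $F(g,p)$, with $y,z\in\supp\mu$, contains an interval.
\end{corollary}

\begin{proof}
Choose $\chi\geq0$ positive at the given point and supported near it. Then $\nu_x\neq0$ for all $x$ near $x^*$, and these $x$ form a set of positive $\lambda$-measure. So for some $x\in\supp\lambda$, the measure $\nu_x$ has a nonzero continuous density. Its support contains an interval. That support lies in the compact set of values $F(g,p)$ with $y,z\in\supp\mu$ and $(g,p)\in\supp\chi$.
\end{proof}

\section{Triangle and simplex-volume consequences}\label{sec:consequences}

In our applications, finding a nondegenerate triple comes down to avoiding right angles.

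\begin{lemma}[Avoiding right angles]\label{lem:right}
Among any $d+1$ distinct nonzero vectors in $\R^d$, there are two, $y$ and $z$, with $y\cdot z\notin\{|y|^2,|z|^2\}$.
\end{lemma}

\begin{proof}
If $y\neq z$ and $y\cdot z=|y|^2$, then $|z|>|y|$. So if the lemma fails, the vectors can be listed as $y_0,\ldots,y_d$ with $y_i\cdot y_j=|y_i|^2$ for $i\leq j$. Then $y_0,\,y_1-y_0,\ldots,y_d-y_{d-1}$ are $d+1$ nonzero orthogonal vectors, which is impossible.
\end{proof}

Let $\mu$ be a Frostman measure of positive exponent, and let $x\in\R^d$. The support of $\mu$ has no isolated points. Take $d+1$ of its points very close to one that differs from $x$, and apply Lemma~\ref{lem:right} with $x$ as the origin. We obtain $y,z\in\supp\mu$ such that the squared side lengths
\begin{equation*}
a_1=|y-z|^2,\qquad a_2=|z-x|^2,\qquad a_3=|x-y|^2
\end{equation*}
are positive and satisfy
\begin{equation}\label{eq:noright}
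(a_2+a_3-a_1)(a_3+a_1-a_2)(a_1+a_2-a_3)\neq0.
\end{equation}
We have $a_1=p_2+p_3-2g_1$, and similarly for $a_2$ and $a_3$. Thus $\nabla_g=-2\nabla_a$, and nondegeneracy may be checked in the variables $a$.

\begin{proof}[Proof of Theorem~\ref{thm:area}]
By Heron's formula,
\begin{equation*}
F:=4\operatorname{Vol}_2(x,y,z)^2=2(a_1a_2+a_2a_3+a_3a_1)-a_1^2-a_2^2-a_3^2.
\end{equation*}
The partial derivatives of $F$ are twice the three factors in \eqref{eq:noright}, and $\det\nabla_a^2F=32$. So $F$ is nondegenerate wherever \eqref{eq:noright} holds.

For each interval $I$, the set of $x$ with $I\subset\Vol_2^x(E)$ is closed, because $E$ is compact. Using intervals with rational endpoints, we see that the set of exceptional pins is Borel. Suppose that its dimension exceeds $(\frac12-c)d$. By Frostman's lemma \cite[Theorem~8.8]{MattilaBook}, there are $(\frac12-c)d$-Frostman measures $\lambda$ and $\mu$ whose supports lie in the exceptional set and in $E$, respectively. Corollary~\ref{cor:triple} then produces a pin in $\supp\lambda$ that is not exceptional, a contradiction.
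\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:angles}]
The perimeter $\sqrt{a_1}+\sqrt{a_2}+\sqrt{a_3}$ is nondegenerate whenever all $a_j$ are positive. For angles, take
\begin{equation*}
F=2\cos\angle yxz=\frac{a_2+a_3-a_1}{\sqrt{a_2a_3}}.
\end{equation*}
Direct differentiation gives
\begin{equation*}
\nabla_aF=\frac1{\sqrt{a_2a_3}}\Big(-1,\ \frac{a_1+a_2-a_3}{2a_2},\ \frac{a_3+a_1-a_2}{2a_3}\Big),
\qquad
\det\nabla_a^2F=-\frac{F}{4a_2^3a_3^3}.
\end{equation*}
So $F$ is nondegenerate under \eqref{eq:noright}. In both cases, apply Corollary~\ref{cor:triple} with $\lambda=\mu$ a Frostman measure on $E$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:simplices}]
Translate so that $x_0=0$. Following \cite{PP}, let $\pi$ be the orthogonal projection onto $\{x_1,\ldots,x_{k-3}\}^\perp\simeq\R^{d'}$, where $d'=d-k+3$. Then $\operatorname{Vol}_k(x_0,\ldots,x_{k-3},x,y,z)$ is a fixed positive multiple of $|\pi x\wedge\pi y\wedge\pi z|$, and
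\begin{equation*}
\dimH(\pi E)\geq\dimH(E)-(k-3)>\Big(\frac12-c\Big)d'.
\end{equation*}
Let $\lambda=\mu$ be a $(\frac12-c)d'$-Frostman measure on $\pi E$. By Corollary~\ref{cor:triple}, it suffices to find a triple in $\supp\mu$ at which
\begin{equation*}
F=|x\wedge y\wedge z|^2=p_1p_2p_3+2g_1g_2g_3-p_1g_1^2-p_2g_2^2-p_3g_3^2
\end{equation*}
is nondegenerate.

When $x=y=z$, we have $\det\nabla_g^2F=32|x|^6$. So there is an open ball meeting $\supp\mu$ in which all triples have $\det\nabla_g^2F\neq0$ and all dot products are positive. Fix $x\in\supp\mu$ in this ball. Lines have $\mu$-measure zero. We can therefore choose pairwise nonparallel points $y_0,\ldots,y_{d'}\in\supp\mu$ in the ball, clustered near a point that is not parallel to $x$. For any two of them, $y$ and $z$,
\begin{equation*}
\partial_{g_1}F=2\big((x\cdot y)(x\cdot z)-|x|^2\,y\cdot z\big)<0.
\end{equation*}
Put $\tilde y=y/(x\cdot y)$ and $\tilde z=z/(x\cdot z)$. Then $\partial_{g_2}F=2(g_1g_3-p_2g_2)$ vanishes exactly when $\tilde y\cdot\tilde z=|\tilde y|^2$. Likewise $\partial_{g_3}F$ vanishes exactly when $\tilde y\cdot\tilde z=|\tilde z|^2$. The vectors $\tilde y_0,\ldots,\tilde y_{d'}$ are distinct and nonzero, so Lemma~\ref{lem:right} gives a pair for which neither happens.
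\end{proof}

\section{Sets that determine few volumes}\label{sec:examples}

The examples are based on Lenz's observation that distances between spheres in orthogonal subspaces are constant; see \cite{Erdos}. We impose this structure on one tuple of balls at a time, in the manner of M\'ath\'e \cite{Mathe}.

\begin{proposition}[Few dot products]\label{prop:lenz}
Let $\Pi_1,\ldots,\Pi_m\subset\R^d$ be linear subspaces of dimension at least $\ell$, and let $0<s<\ell-m$. Let $\Gamma(x_1,\ldots,x_m)$ be the vector consisting of all $|x_i|^2$ and of all $x_i\cdot x_j$ with $\Pi_i\perp\Pi_j$. Then there is a compact set $E\subset\R^d$ with $\dimH(E)\geq s$ and
\begin{equation*}
\mathcal H^1\big(\{\Gamma(x_1,\ldots,x_m):x_1,\ldots,x_m\in E\text{ distinct}\}\big)=0.
\end{equation*}
\end{proposition}

\begin{proof}
The $s$-energy defines a Hilbertian norm
\begin{equation*}
\|\sigma\|^2=\iint|x-y|^{-s}\,d\sigma(x)\,d\sigma(y)=C_{d,s}\int|\widehat\sigma(\zeta)|^2|\zeta|^{s-d}\,d\zeta.
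\end{equation*}
We use two operations. Each changes a positive measure by as little as we wish in this norm.

\textit{Slicing.} Let $\sigma$ have bounded density and compact support in an affine plane. Foliate that plane by parallel planes, or by concentric spheres within parallel planes, with leaves of dimension greater than $s$. By Fubini's theorem and polar coordinates, $\sigma$ is an average of measures of uniformly bounded norm, each supported on the intersection of a leaf with $\supp\sigma$. The mean of $M$ independent random choices among them is at expected squared distance $\lesssim1/M$ from $\sigma$. So we may replace $\sigma$ by a measure on finitely many leaves, without enlarging the support.

\textit{Thickening.} We may convolve a measure of finite energy with a probability measure supported very near the origin. The change in norm is small by dominated convergence on the Fourier side. A strict upper bound for the content $\mathcal H^1_\infty$ of a compact set also holds for its small neighborhoods.

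Now let $\sigma$ have bounded density on $\R^d$ and compact support in a bounded open set $\mathcal O$. Let $B_1,\ldots,B_m$ be disjoint closed balls, and let $\eps>0$. We construct another such pair $(\sigma',\mathcal O')$ with
\begin{equation}\label{eq:stage}
\overline{\mathcal O'}\subset\mathcal O,\qquad\|\sigma'-\sigma\|<\eps,\qquad
\mathcal H^1_\infty\Big(\Gamma\Big(\prod_i\big(\overline{\mathcal O'}\cap\tfrac12B_i\big)\Big)\Big)<\eps.
\end{equation}
First slice each $\sigma|_{B_i}$ into finitely many pieces, each having bounded density on a translate of $\Pi_i$. Let $P$ be the number of ways to choose one piece for each $i$. We treat these choices in turn.

Suppose the chosen pieces lie in the planes $b_i+\Pi_i$. If $\Pi_i\perp\Pi_j$, then on these planes
\begin{equation*}
x_i\cdot x_j=x_i\cdot b_j+b_i\cdot x_j-b_i\cdot b_j.
\end{equation*}
Slice the $i$th piece along the common level sets of $|x|^2$ and of the functions $x\cdot b_j$, $j\neq i$. These level sets are spheres of dimension at least $\ell-m>s$. After this, $\Gamma$ takes finitely many values on the product of the chosen supports. Thicken each chosen piece within its plane, so that it again has bounded density there. If the thickening is slight enough, the image of the product under $\Gamma$ has content less than $\eps/P$, and the same bound persists for the choices treated earlier.

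When all $P$ choices have been treated, thicken the whole measure slightly in $\R^d$ to obtain $\sigma'$. Let $\mathcal O'$ be a small neighborhood of $\supp\sigma'$. If all the thickenings are slight enough, no mass from outside $B_i$ comes near $\frac12B_i$, and \eqref{eq:stage} holds.

Start from a nonzero measure $\sigma_0$ and iterate. Let every tuple of disjoint balls with rational centers and radii occur infinitely often, and let the errors $\eps$ have sum less than $\|\sigma_0\|$. The measures converge to a nonzero positive measure of finite $s$-energy, supported on the intersection $E$ of the sets $\overline{\mathcal O}$. Hence $\dimH(E)\geq s$. Every tuple of distinct points lies in one of the countably many products $\prod_i\frac12B_i$, so the conclusion follows from \eqref{eq:stage}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:examples}]
The squared volume of a simplex is a polynomial in the dot products of its vertices, and it vanishes if two vertices coincide. Polynomials map $\mathcal H^1$-null sets to null sets. We apply Proposition~\ref{prop:lenz} in three ways.

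For (1), take $m=k+1$ mutually orthogonal subspaces of dimension $\lfloor d/(k+1)\rfloor$. Then $\Gamma$ contains all the dot products.

For (2), take $m=k+1$, let $\dim\Pi_1=\lfloor d/2\rfloor$, and let $\Pi_2=\cdots=\Pi_m=\Pi_1^\perp$. The dot products missing from $\Gamma$ involve only the last $k$ vertices. They are constant once the base is fixed.

For (3), take $m=2$ orthogonal subspaces of dimension $\lfloor d/2\rfloor$, and use the identity $|x_1\wedge x_2|^2=|x_1|^2|x_2|^2-(x_1\cdot x_2)^2$.
\end{proof}

\section{Future directions}\label{sec:future}

Our results place the threshold for triangle areas between $d/3-O(1)$ and $(\frac12-c)d$, but they do not determine it. The restriction to dimensions near $d/2$ comes from Lemma~\ref{lem:decomposition}, where resonance forces small doubling.

\begin{question}[The sharp asymptotic threshold]
Fix $k\geq2$. Is the dimensional threshold for $\Vol_k(E)$ to have positive measure equal to $(1+o(1))\,d/(k+1)$ as $d\to\infty$?
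\end{question}

A second problem concerns low dimensions. Our proof treats a loss of $R^{10}$ as negligible compared with $R^d$, so it says nothing when $d$ is small. In $\R^3$, the threshold for a positive measure set of triangle areas lies between $1$ and $3/2$ by \cite{BFIOP}. It would be interesting to know whether it is already less than $3/2$.

\end{document}
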